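\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\ft}{\widehat}
\newcommand{\cj}{\overline}
\newcommand{\jb}[1]{\langle #1\rangle}
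\newcommand{\scrit}{s_{\textup{crit}}}

\begin{document}

\title[Almost sure blow-up for the defocusing cubic NLS]
{Almost sure blow-up for the defocusing cubic nonlinear Schr\"odinger equation on $\R^d$ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic nonlinear Schr\"odinger equation (NLS) $i\partial_t u+\Delta u=|u|^2u$ on $\R^d$ with Wiener randomized initial data, and show that almost sure global well-posedness is false in all sufficiently large dimensions. There are three results. (i) For randomization by independent signs, we construct functions of any prescribed Sobolev regularity $s\ge0$, with mass in every unit frequency cube, whose randomization blows up in finite time with probability one. (ii) For identically distributed coefficients with a non-zero atom, blow-up can occur with positive probability; for Gaussian coefficients, the amplitude of the solution can have a polynomial tail. (iii) The equation has a smooth self-similar blow-up solution. This solution comes from a zero of an entire function that appears in the limit $d\to\infty$. We do not need it to be stable: a Borsuk--Ulam argument places all the samples on a manifold of finite codimension.
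\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
This paper concerns the long time behavior of solutions to the defocusing cubic NLS
\begin{equation}\label{NLS}
\begin{cases}
i\partial_t u+\Delta u=|u|^2u,\\
u|_{t=0}=u_0,
\end{cases}
\qquad (t,x)\in\R\times\R^d,
\end{equation}
when $u_0$ is random. The critical Sobolev index is $\scrit=\frac{d-2}{2}$, so the equation is energy-critical for $d=4$ and energy-supercritical for $d\ge5$. We write $S(t)=e^{it\Delta}$.

Following the work of Bourgain \cite{Bo} and Burq--Tzvetkov \cite{BT} on compact domains, B\'enyi--Oh--Pocovnicu \cite{BOP} studied \eqref{NLS} with $u_0=\phi^\omega$, the Wiener randomization of a function $\phi\in H^s(\R^d)$. For $d\ge3$ and $\frac{d-1}{d+1}\scrit<s\le\scrit$, they proved almost sure local well-posedness and small data scattering. They also showed \cite[Theorem 1.3]{BOP} that there is almost surely a global solution in the class
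\begin{equation}\label{class}
S(t)\phi^\omega+C_tH^{\scrit}_x,
\end{equation}
under two hypotheses. Hypothesis (A) is a probabilistic a priori bound on $u-S(t)\phi^\omega$ in $H^{\scrit}$ on bounded time intervals. Hypothesis (B), which is known for $d=4$, is deterministic global well-posedness in $H^{\scrit}$ with space-time bounds. This leaves a basic question: \emph{does almost sure global well-posedness hold without hypotheses?}

The local theory has since been extended to lower regularities; see, for example, \cite{DLM,CFU}. For energy-critical equations there are also several affirmative global results \cite{KMV,DLM,OOP,Sp,SSW}, for radial $\phi$, for other randomizations, or for lower powers.

The question is of a different nature in the energy-supercritical case. Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} constructed smooth blow-up solutions of \eqref{NLS} for $d=8,9$, modeled on imploding compressible flows; see also \cite{CGSS}. More recently, Buck--Carballeira--G\'omez-Serrano--Shi \cite{BCGS} gave a computer-assisted construction of self-similar blow-up for the nonlinearity $|u|^{p-1}u$ with $(d,p)=(3,27),(4,9),(5,7)$. Thus Hypothesis (B) can fail. These works, however, produce sets of data of finite codimension, and one may hope that random data miss such sets. Compare the open problems in Deng--Nahmod--Yue \cite[Section 9]{DNY}.

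The closest result to ours is a recent preprint of OpenAI \cite{OAI}. It constructs a \emph{stable} blow-up on $\mathbb T^{12}$ for a sufficiently large odd power, and deduces that Gaussian data blow up with positive probability. The construction rests on the limit $p\to\infty$ and does not apply to the cubic equation. We are not aware of an earlier result showing that random data for \eqref{NLS} blow up with positive probability.

\subsection{Wiener randomization}
We normalize the Fourier transform by $f(x)=\int e^{ix\cdot\xi}\ft f(\xi)\,d\xi$. Let $\psi\in C_c^\infty(\R^d)$ be supported in $[-1,1]^d$, with $\sum_{n\in\Z^d}\psi(\xi-n)=1$. Given independent mean zero random variables $\{g_n\}_{n\in\Z^d}$ on a probability space $(\Omega,\mathcal F,P)$, the Wiener randomization of $\phi$ (see \cite{ZF,LM,BOP}) is
\begin{equation}\label{rand}
\phi^\omega=\sum_{n\in\Z^d}g_n(\omega)\psi(D-n)\phi .
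\end{equation}
The theory in \cite{BOP} applies to any such $\psi$ and any uniformly sub-Gaussian coefficients with independent real and imaginary parts. The two standard examples are Gaussians and Bernoulli signs, $P(g_n=\pm1)=\frac12$.

In our first theorem we assume that, for some $r_0>0$,
\begin{equation}\label{plateau}
\psi=1\ \text{ on }B(0,r_0),\qquad \psi=0\ \text{ on }B(n,r_0)\ \text{ for }n\in\Z^d\setminus\{0\}.
\end{equation}
This holds when $\psi$ is the characteristic function of the unit cube, mollified at a small scale.

We work in the Wiener algebra $\A=\A(\R^d)$, with norm $\|f\|_\A=\|\ft f\|_{L^1}$. The Cauchy problem \eqref{NLS} is locally well-posed in $\A$; see Lemma \ref{LEM:LWP}.

\subsection{Main results}
There is an integer $d_0$ for which the following three theorems hold. The function $Q$ and the number $\be$ in the first are those of Theorem \ref{THM:3}.

\begin{theorem}[Almost sure blow-up]\label{THM:1}
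Let $d\ge d_0$, let $\psi$ satisfy \eqref{plateau}, and let $g_n=\pm1$ be independent Bernoulli signs. Let $T$ be sufficiently large, and let $\{b_n\}_{n\ne0}$ be any square summable sequence of non-negative numbers. Then there exists $\phi\in L^2\cap\A$ with
\[
\|\psi(D-n)\phi\|_{L^2}=b_n\qquad\text{for all }n\in\Z^d\setminus\{0\}
\]
such that the following statements hold for every $\omega\in\Omega$.
\begin{itemize}
\item[\textup{(i)}] The solution $u$ to \eqref{NLS} with $u_0=\phi^\omega$ belongs to $C([0,T);L^2\cap\A)$. As $t\uparrow T$, we have $\|u(t)\|_{L^d}\to\infty$ and
\[
(T-t)^{\frac12}\big(1-\tfrac tT\big)^{-i\be}\,u\big(t,\sqrt{T-t}\;\cdot\,\big)\longrightarrow g_0(\omega)Q\quad\text{in }\A .
\]
\item[\textup{(ii)}] There is no solution with $u_0=\phi^\omega$ in $C([0,T];L^2\cap L^d)$. In particular, there is none in the class \eqref{class} on $[0,T]$.
\end{itemize}
\end{theorem}

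We have $\phi\in H^s$ if and only if $\sum\jb{n}^{2s}b_n^2<\infty$. Hence, for each $0\le s<\scrit$, we may take $\phi\in H^s\setminus H^{\scrit}$ with every $b_n>0$. The law of $\phi^\omega$ then has no atoms. Therefore, for $d\ge d_0$, \emph{the conclusion of \cite[Theorem 1.3]{BOP} is false without hypotheses, at every regularity considered there, and it can fail with probability one.}

We may also take $\phi\in H^\infty$. Then $u-S(t)\phi^\omega\in C([0,T);H^{\scrit})$, and its norm tends to infinity by (i) and the embedding $H^{\scrit}\subset L^d$. So Hypothesis (A) itself fails.

Next, we consider other distributions. Here \eqref{plateau} is not needed.

\begin{theorem}[Atomic and Gaussian coefficients]\label{THM:2}
Let $d\ge d_0$ and let the $g_n$ be independent and identically distributed. Denote by $u^\omega\in C([0,T_\omega);\A)$ the maximal solution with data $\phi^\omega$.
\begin{itemize}
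\item[\textup{(i)}] If the law of $g_0$ has an atom at a non-zero point, then there exists $\phi\in\mathcal S(\R^d)$ such that, with positive probability, $T_\omega=1$ and $\|u^\omega(t)\|_{L^\infty}\to\infty$ as $t\uparrow1$.
\item[\textup{(ii)}] If $g_0$ is a standard complex Gaussian, then there exist $\phi\in\mathcal S(\R^d)$ and $c,C>0$ such that, for all $R\ge1$,
\[
P\Big(\sup_{0\le t<\min(T_\omega,1)}\|u^\omega(t)\|_{L^\infty}>R\Big)\ge cR^{-C}.
\]
\end{itemize}
\end{theorem}

In (ii), the amplitude of the linear solution has a Gaussian tail, while that of the nonlinear solution has infinite moments. Both theorems rest on the following deterministic result.

\begin{theorem}[Self-similar blow-up]\label{THM:3}
Let $d\ge d_0$. There exist $\be\in\R$ and a smooth radial function $Q\in\A\setminus L^d(\R^d)$ such that
\begin{equation}\label{U}
U(t,x)=(1-t)^{-\frac12+i\be}\,Q\Big(\frac{x}{\sqrt{1-t}}\Big)
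\end{equation}
solves the defocusing cubic NLS for $t<1$.
\end{theorem}

Let us describe the proofs. We write $Q$ as a superposition of spherical waves. Independent directions in $\R^d$ are almost orthogonal, with Gaussian fluctuations of size $d^{-1/2}$. As a result, at frequencies of size $d^{1/4}$, the profile equation converges to a quadratic Volterra equation. This equation contains one complex parameter $c$, which encodes the amplitude and $\be$. Its solution decays exactly when a certain entire function vanishes at $c$, and Hadamard's theorem provides a zero. No computer assistance is used.

The data which blow up like $U$ contain the zero set of a map $F$ from a ball in $\A$ to $\R^k$. Finite codimensional stability of this kind, and its use in localizing the data, go back to Li \cite{Li} for self-similar solutions of NLS; see also \cite{BCGS}. The proof is particularly short in $\A$.

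For Theorem \ref{THM:1}, we have to solve the uncountably many equations $F(\phi^\omega)=0$ with a single $\phi$. We let the piece of $\phi$ in the $j$th cube vary over a sphere of dimension $k2^{j-1}$, and expand $F(\phi^\omega)$ in the Walsh basis. The Borsuk--Ulam theorem for products of spheres, due to Fadell--Husseini \cite{FH} and Ramos \cite{Ra}, then makes all the non-constant coefficients vanish at once. The same doubling of dimensions appears in Guth's work on polynomial partitioning \cite{Gu}.

\begin{remark}
We point out what is not proved. The dimension $d_0$ is not explicit, and we say nothing about \eqref{NLS} for $d<d_0$. The function $\phi$ in Theorem \ref{THM:1} is specially constructed, and the argument uses the two-point distribution in an essential way. Whether Gaussian data for \eqref{NLS} can blow up with positive probability is left open.
\end{remark}

\begin{remark}
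The construction in Sections \ref{SEC:6} and \ref{SEC:7} uses only that the power is an odd integer and that the profile lies in $\A$. For the power $p$, the factor $\frac12$ in the proof of Proposition \ref{PROP:F} becomes $4^{-1/(p-1)}$. The profiles of \cite{BCGS} lie in $\dot H^{s_1}\cap\dot H^{s_2}\subset\A$ with $s_1<\frac d2<s_2$. Hence self-similar blow-up for every choice of signs, as in Theorem \ref{THM:1}, also occurs for $(d,p)=(3,27),(4,9),(5,7)$.
\end{remark}

Section \ref{SEC:2} contains the function spaces and the local theory. In Section \ref{SEC:3}, we derive the profile equation and solve its limit. The convergence to this limit is proved in Section \ref{SEC:4}, and Theorem \ref{THM:3} follows in Section \ref{SEC:5}. We construct $F$ in Section \ref{SEC:6} and prove Theorems \ref{THM:1} and \ref{THM:2} in Section \ref{SEC:7}. Implicit constants are independent of $d$ in Sections \ref{SEC:3}--\ref{SEC:5}.

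\section{Function spaces and their properties}\label{SEC:2}

Solutions are always understood in the sense of the Duhamel formula. The space $\A$ is a Banach algebra with $\|f\|_{L^\infty}\le\|f\|_\A$. Complex conjugation, $S(t)$, and the dilations $f\mapsto f(\mu\,\cdot)$ are isometries of $\A$. The subspace $\D=\{f:\ft f\in C_c^\infty\}$ is dense. We regard $\A$ as a real Banach space.

\begin{lemma}\label{LEM:LWP}
For $u_0\in\A$, \eqref{NLS} has a unique maximal solution $u\in C([0,T_*);\A)$. For each $t_0>0$, the set of data with $T_*>t_0$ is open, and on it the map $u_0\mapsto u\in C([0,t_0];\A)$ is smooth. If also $u_0\in H^s$ with $s\ge0$, then $u\in C([0,T_*);H^s)$.
\end{lemma}

\begin{proof}
By the algebra property, the Duhamel map is a polynomial map and is a contraction on a ball for a time $\sim\|u_0\|_\A^{-2}$. This gives the first two statements. Young's inequality gives $\||u|^2u\|_{H^s}\les\|u\|_\A^2\|u\|_{H^s}$. The last statement follows from local existence in $\A\cap H^s$ and Gronwall's inequality.
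\end{proof}

The next lemma allows us to compare our solutions with those in the class \eqref{class}. Its proof is the usual one for unconditional uniqueness; see \cite{CKSTT}.

\begin{lemma}\label{LEM:uniq}
Let $d\ge4$. Two solutions $u_1,u_2\in C([0,t_0];L^2\cap L^d)$ with the same initial data coincide.
\end{lemma}

\begin{proof}
Let $\eps>0$. Since the orbits are compact in $L^d$, we have $|u_1|^2+|u_2|^2\le V+M$, where $\|V\|_{L^\infty_tL^{d/2}_x}\le\eps$ and $M$ is a constant. The norm $N(\tau)$ of $u_1-u_2$ in $L^\infty_tL^2_x\cap L^2_tL_x^{2d/(d-2)}$ on $[0,\tau]$ is finite. The endpoint Strichartz estimate \cite{KT} gives $N(\tau)\les(\eps+M\tau)N(\tau)$. We choose $\eps$ and then $\tau$ small, and iterate.
\end{proof}

For the profile equation, we use two spaces of complex-valued functions of $\rho>0$. Let
\[
w(\rho)=(1+\rho^{-\frac12})e^{-\rho}.
\]
We denote by $Y$ the space with norm $\|f\|_Y=\|f/w\|_{L^\infty}$. We denote by $X$ the space of functions $\al(\rho)=-\int_\rho^\infty f$ with $f\in Y$, normed by $\|\al\|_X=\|\al'\|_Y$, and we set $X_0=\{h\in X:h(0)=0\}$. Functions in the unit ball of $X$ satisfy $|\al(\rho)|\les e^{-\rho}$ and are uniformly $\frac12$-H\"older continuous on $[0,\infty)$.

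\section{The profile equation and its limit}\label{SEC:3}

\subsection{Spherical waves}
Let $\Theta_1,\Theta_2,\Theta_3$ be independent and uniformly distributed on $S^{d-1}$. Let $G=(\Theta_i\cdot\Theta_j)$ be their Gram matrix, which is almost surely positive definite. In Sections \ref{SEC:3}--\ref{SEC:5}, $\E$ is the expectation in these variables.

Put $J(x)=\E\,e^{ix\cdot\Theta_1}$. This function is real-valued, and $f\mapsto\int_0^\infty f(r)J(rx)\,dr$ is an isometry from $L^1(0,\infty)$ into $\A$. Rotation invariance gives the classical product formula (cf.~\cite{Ki})
\begin{equation}\label{prod}
J(r_1x)J(r_2x)J(r_3x)=\E\,J\big(|r_1\Theta_1+r_2\Theta_2+r_3\Theta_3|\,x\big).
\end{equation}

For $\vt,\vp\in(0,\frac\pi2)$, define
\begin{gather*}
\nu=(\cos\vt\cos\vp,\ \sin\vt,\ \cos\vt\sin\vp),\qquad \gamma=(\nu\cdot G\nu)^{\frac12},\qquad \s=\nu/\gamma,\\
\Phi=\s_1^2-\s_2^2+\s_3^2-1=\gamma^{-2}\cos2\vt-1 .
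\end{gather*}
Set $\ld=\sqrt d$. For $\al_1,\al_2,\al_3\in X$, let
\begin{equation}\label{T}
\TT_{d,\be}(\al_1,\al_2,\al_3)(\rho)=\sqrt\ld\,\rho\;\E\int_0^{\frac\pi2}\!\!\int_0^{\frac\pi2}e^{i\ld\rho^2\Phi}\,m\;d\vt\,d\vp,
\end{equation}
where
\[
m=\Big(\frac{\s_1\s_3}{\sqrt\ld\,\s_2}\Big)^{-2i\be}\al_1(\rho\s_1)\,\cj{\al_2(\rho\s_2)}\,\al_3(\rho\s_3)\,\gamma^{-3}\cos\vt .
\]

\begin{lemma}\label{LEM:ansatz}
Suppose that $\al\in X$, $A>0$, and $\be\in\R$ satisfy
\begin{equation}\label{profile}
\al'=2iA^2\ld^{\frac12-i\be}\,\TT_{d,\be}(\al,\al,\al).
\end{equation}
Let $a(r)=A\al(r/\sqrt\ld)$. Then
\begin{equation}\label{ansatz}
U(t,x)=\int_0^\infty e^{i(1-t)r^2}r^{-2i\be}a\big(r\sqrt{1-t}\big)J(rx)\,dr
\end{equation}
is of the form \eqref{U}, with $Q=U(0)$, and is a solution in $C((-\infty,1);\A)$.
\end{lemma}

\begin{proof}
The form \eqref{U} follows by rescaling $r$. Since $a$ and $ra'$ are integrable, $t\mapsto S(-t)U(t)$ is $C^1$ with values in $\A$. At $t=0$,
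\begin{equation}\label{lin}
i\partial_t\big(S(-t)U\big)=-\frac i2\int_0^\infty e^{ir^2}r^{-2i\be}\,ra'(r)J(rx)\,dr .
\end{equation}
By scaling, it suffices to check that this equals $|Q|^2Q$.

We expand $Q\cj QQ$, apply \eqref{prod}, and substitute $(r_1,r_2,r_3)=r\s$. Then $|\sum r_j\Theta_j|=r$ and $dr_1dr_2dr_3=r^2\gamma^{-3}\cos\vt\,dr\,d\vt\,d\vp$. All the integrals converge absolutely, and we obtain
\[
|Q|^2Q=A^3\ld^{-i\be}\int_0^\infty e^{ir^2}r^{-2i\be}\,r\,\TT_{d,\be}(\al,\al,\al)\big(r/\sqrt\ld\big)J(rx)\,dr .
\]
By \eqref{profile}, this agrees with \eqref{lin}.
\end{proof}

\subsection{The limiting equation}
Define the symmetric bilinear operator
\[
B(f,h)(\rho)=\int_0^{\frac\pi2}e^{-2\rho^4\cos^2\vp\sin^2\vp}f(\rho\cos\vp)\,h(\rho\sin\vp)\,d\vp .
\]
We show in Section \ref{SEC:4} that $\TT_{d,\be}$ converges to
\begin{equation}\label{Tinf}
\TT_\infty(\al_1,\al_2,\al_3)=\kappa\,\cj{\al_2(0)}\,B(\al_1,\al_3),\qquad \kappa=\int_0^\infty e^{-2is^2}ds=\sqrt{\frac\pi8}\,e^{-\frac{\pi i}4}.
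\end{equation}
This leads us to the problem
\begin{equation}\label{limit}
\al'+cB(\al,\al)=0,\qquad\al(0)=1,\qquad c\in\C .
\end{equation}

We first record two bounds. For $\vp\le\frac\pi4$, put $y=\rho\sin\vp$. Then
\begin{equation}\label{kernel}
e^{-2\rho^4\cos^2\vp\sin^2\vp}\,d\vp\le\sqrt2\,\rho^{-1}e^{-\rho^2y^2}dy,
\end{equation}
and the range $\vp\ge\frac\pi4$ is symmetric. Hence
\begin{equation}\label{B1}
|B(f,h)(\rho)|\les\jb\rho^{-2}\sup_{[0,\rho]}|f|\,\sup_{[0,\rho]}|h| .
\end{equation}
In particular, solutions to \eqref{limit} are unique by Gronwall's inequality. Next, let $f^*(\rho)=\sup_{[\rho,\infty)}|f|$. Treating $y\le1$ and $y>1$ separately, we have, for $\rho\ge2$,
\begin{equation}\label{B2}
|B(f,h)(\rho)|\les\rho^{-2}\big(\|f\|_\infty h^*(\rho-1)+\|h\|_\infty f^*(\rho-1)\big)+e^{-\rho^2}\|f\|_\infty\|h\|_\infty .
\end{equation}

\begin{proposition}\label{PROP:limit}
The set of $c\in\C$ for which \eqref{limit} has a solution in $X$ is non-empty and discrete, and it does not contain $0$.
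\end{proposition}

\begin{proof}
Let
\[
f_0=1,\qquad f_{n+1}(\rho)=\sum_{i+j=n}\int_0^\rho B(f_i,f_j),\qquad \al_c=\sum_{n\ge0}(-c)^nf_n .
\]
The functions $f_n$ are non-negative and non-decreasing.

\smallskip\noindent
$\bullet$ {\bf Step 1:} An upper bound.
We bound the exponential in $B$ by $1$ and use
\[
\int_0^{\frac\pi2}\cos^i\vp\,\sin^j\vp\,d\vp=\frac{\Gamma(\frac{i+1}2)\Gamma(\frac{j+1}2)}{2\Gamma(\frac{i+j}2+1)} .
\]
By induction, $f_n(\rho)\le\sqrt\pi\,(\sqrt\pi\rho/2)^n/\Gamma(\frac{n+1}2)$. So the series converges locally uniformly and solves \eqref{limit}. Moreover, for $\tau\ge1$, the increasing function $\al_{-\tau}$ satisfies $\al_{-\tau}(\rho)\les e^{\tau^2\rho^2}$. For $\rho\ge2\tau$, \eqref{kernel} now gives
\[
\al_{-\tau}'(\rho)\les\frac\tau\rho\,\al_{-\tau}(\rho)\int_0^\infty e^{-(\rho^2-\tau^2)y^2}dy\les\frac{\tau}{\rho^2}\,\al_{-\tau}(\rho).
\]
Therefore
\[
\sum_n\tau^n\|f_n\|_\infty=\al_{-\tau}(\infty)\les\al_{-\tau}(2\tau)\les e^{4\tau^4}.
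\]
It follows that $c\mapsto\al_c$ is continuous in the supremum norm, and that
\[
Z(c):=\lim_{\rho\to\infty}\al_c(\rho)
\]
is an entire function of order at most $4$, with $Z(0)=1$.

\smallskip\noindent
$\bullet$ {\bf Step 2:} A lower bound.
Let $f(\rho)=\frac{\tau\rho}{16}\exp\big(\frac{\tau^2\rho^2}{128}-\rho^4\big)$. Since $\cos^4\vp+\sin^4\vp+2\cos^2\vp\sin^2\vp=1$, we have
\[
\tau B(f,f)=\frac{\tau^2\rho}{32}f,\qquad f'\le\Big(\frac1\rho+\frac{\tau^2\rho}{64}\Big)f .
\]
Thus $f'\le\tau B(f,f)$ for $\tau\rho\ge8$, while $f\le\frac12e^{1/2}<1\le\al_{-\tau}$ for $\tau\rho\le8$. Beyond $\rho=8/\tau$, the difference $\al_{-\tau}-f$ is therefore non-decreasing as long as it is positive. So it is always positive. Evaluating at $\rho=\tau/16$, we obtain
\begin{equation}\label{lower}
Z(-\tau)\ge\exp(2^{-16}\tau^4)\qquad\text{for }\tau\ge16 .
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 3:} $Z$ has a zero.
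Suppose not. The set of $c\ge0$ for which the real-valued function $\al_c$ satisfies $\inf\al_c>0$ contains $0$ and is open in $[0,\infty)$. It is also closed. Indeed, at a limit point we have $\al_c\ge0$, so that $\al_c$ is non-increasing and $\inf\al_c=Z(c)\ne0$. Consequently,
\begin{equation}\label{upper}
0<Z(c)\le1\qquad\text{for all }c\ge0 .
\end{equation}
By Hadamard's factorization theorem, $Z=e^{H}$ for a polynomial $H$ of degree at most $4$. By \eqref{lower}, the coefficient of $c^4$ in $H$ has positive real part. Then $|Z(c)|\to\infty$ as $c\to+\infty$, contradicting \eqref{upper}.

\smallskip\noindent
$\bullet$ {\bf Step 4:} Decay.
If $\al_c\in X$, then $Z(c)=0$. Conversely, let $Z(c)=0$ and $h=\al_c$. Integrating \eqref{limit} from infinity and using \eqref{B2}, we have
\begin{equation}\label{rec}
h^*(\rho)\le C\rho^{-1}h^*(\rho-1)+Ce^{-\rho},\qquad\rho\ge2 .
\end{equation}
Since $Ce/\rho\le\frac12$ for large $\rho$, iteration shows that $e^\rho h^*(\rho)$ is bounded. As $\cos\vp+\sin\vp\ge1$, we get $|B(h,h)|\les e^{-\rho}$, and so $h\in X$. The set in the statement is thus the zero set of $Z$.
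\end{proof}

From now on, we fix a zero $c_*$ of $Z$ and write $\al_*=\al_{c_*}\in X$.

\begin{lemma}\label{LEM:inv}
There exists $\chi\in Y$ such that
\[
\mathcal L(h,\mu)=h'+2c_*B(\al_*,h)-\mu\chi
\]
is an isomorphism from $X_0\times\C$ onto $Y$.
\end{lemma}

\begin{proof}
Let $f\in L^1$. By \eqref{B1} and Picard iteration, the Volterra problem
\[
h'+2c_*B(\al_*,h)=f,\qquad h(0)=0,
\]
has a unique solution. It satisfies $\|h\|_\infty\les\|f\|_{L^1}$ and has a limit $\ell(f)$ at infinity. Let $\chi$ be the characteristic function of $[R,R+1]$. For $f=\chi$, the solution vanishes on $[0,R]$, and \eqref{B1} gives $\ell(\chi)=1+O(R^{-1})$. Fix $R$ with $\ell(\chi)\ne0$.

Given $f\in Y$, the equation $\mathcal L(h,\mu)=f$ with $h(0)=h(\infty)=0$ forces $\mu=-\ell(f)/\ell(\chi)$, and then has exactly one solution $h$. By \eqref{B2} and $|\al_*|\les e^{-\rho}$, this solution satisfies \eqref{rec}. Hence $h\in X_0$, as before. Thus $\mathcal L$ is a bounded bijection.
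\end{proof}

\section{Trilinear estimates in high dimensions}\label{SEC:4}

In this section, we justify \eqref{Tinf}. The norm of $\TT_{d,\be}$ is its norm as a real-trilinear map from $X^3$ to $Y$.

\begin{proposition}\label{PROP:T}
Fix $C_0>0$, and let $|\be|\log\ld\le C_0$. For large $d$, the operator $\TT_{d,\be}$ is bounded and depends continuously on $\be$. Moreover,
\[
\lim_{d\to\infty}\ \sup_{|\be|\log\ld\le C_0}\|\TT_{d,\be}-\TT_\infty\|=0 .
\]
\end{proposition}

\begin{proof}
Let $\|\al_j\|_X\le1$ for $j=1,2,3$. We prove the bound
\begin{equation}\label{unif}
|\TT_{d,\be}(\al_1,\al_2,\al_3)(\rho)|\les\jb\rho^{-\frac12}e^{-\rho},
\end{equation}
and convergence to $\TT_\infty$ for $\rho$ in compact subsets of $(0,\infty)$, uniformly in $\al_j$ and $\be$. This suffices. Indeed, $\TT_\infty$ then also obeys \eqref{unif}, and the right-hand side of \eqref{unif} is $o(w(\rho))$ both as $\rho\to0$ and as $\rho\to\infty$. For the same reason, continuity in $\be$ follows from \eqref{unif} and dominated convergence.

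\smallskip\noindent
$\bullet$ {\bf Step 1:} Preliminary bounds.
Let $\Lambda\in(0,1]$ be the least eigenvalue of $G$. Then $\gamma^2\ge\Lambda$ and $|G_{ij}|\le1-\Lambda$ for $i\ne j$. With $e_2=\nu_1\nu_2+\nu_1\nu_3+\nu_2\nu_3\in[0,1]$, we have
\[
(\s_1+\s_2+\s_3)^2\ge\frac{1+2e_2}{1+2(1-\Lambda)e_2}\ge1+\frac23\Lambda e_2 .
\]
Set $y_1=\sin2\vt$ and $y_2=\cos\vt\sin2\vp$. Then $2e_2\ge y_1+y_2\cos\vt$ and $y_2\le y_2\cos\vt+\frac12y_1$, so $e_2\ge\frac14(y_1+y_2)$. Hence, for an absolute constant $c_1>0$,
\begin{equation}\label{gain}
e^{-\rho(\s_1+\s_2+\s_3)}\le e^{-\rho}\,e^{-c_1\Lambda\rho(y_1+y_2)} .
\end{equation}
We also note that $\nu_j\ge\frac12\min(y_1,y_2)$ and that, for any non-increasing $f\ge0$,
\begin{equation}\label{int}
\int_0^{\frac\pi2}f(y_1)\,d\vt\les\int_0^1f(y)\,dy,\qquad \cos\vt\int_0^{\frac\pi2}f(y_2)\,d\vp\les\int_0^1f(y)\,dy .
\end{equation}

\smallskip\noindent
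$\bullet$ {\bf Step 2:} Directions which are not almost orthogonal.
Let $\dl=d^{-3/8}$, and let $\mathcal B$ be the event that $|G_{ij}|>\dl$ for some $i\ne j$. Since $\E\,G_{12}^8\les d^{-4}$, this event has probability $O(d^{-1})$.

By Gram--Schmidt, $\det G$ is a product of two independent Beta variables with parameters $(\frac{d-1}2,\frac12)$ and $(\frac{d-2}2,1)$. As $\Lambda\ge\frac19\det G$, we have $\E\Lambda^{-7}\les1$ for large $d$. By \eqref{gain}, \eqref{int}, and the Cauchy--Schwarz inequality, the contribution of $\mathcal B$ to \eqref{T} is
\[
\les\sqrt\ld\,\rho\jb\rho^{-2}e^{-\rho}\,\E\big[\mathbf 1_{\mathcal B}\Lambda^{-\frac72}\big]\les d^{-\frac14}\jb\rho^{-1}e^{-\rho}.
\]
This is acceptable for both claims.

In the remaining steps, we work outside $\mathcal B$. There $\Lambda\sim1$, and $\gamma=1+O(\dl)$ in $C^2$. In particular,
\begin{equation}\label{phase}
\partial_\vt\Phi=-2\sin2\vt+O(\dl),\qquad\partial_\vt^2\Phi=-4\cos2\vt+O(\dl).
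\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 3:} Proof of \eqref{unif}.
If $\sqrt\ld\rho\le2$, it suffices to take absolute values. Otherwise, let $\vt_1=(\sqrt\ld\rho)^{-1}$. By \eqref{gain} and \eqref{int}, the range $\vt\le\vt_1$ contributes $O(\jb\rho^{-1}e^{-\rho})$.

For the remaining range, we estimate the variation of $m$. We have $\s_j\sim\nu_j$, $|\partial_\vt\s_j|\les1$, and $|\partial_\vt\log(\s_1\s_3/\s_2)|\les\vt^{-1}+(\cos\vt)^{-1}$. Therefore, with some $c_2>0$,
\[
|\partial_\vt m|\les e^{-\rho}\Big\{e^{-c_2\rho y_1}+\frac{|\be|\cos\vt}{\vt}\,e^{-c_2\rho y_2}+\rho\cos\vt\;w(c_2\rho y_1)\,w(c_2\rho y_2)\Big\}.
\]
Note that $\int_0^1w(c_2\rho y)\,dy\les\min(\rho^{-1/2},\rho^{-1})$. By \eqref{int} and the assumption on $\be$,
\begin{equation}\label{var}
\int_0^{\frac\pi2}\!\!\int_{\vt_1}^{\frac\pi2}|\partial_\vt m|\,d\vt\,d\vp\les\frac{1+|\be|\log(\sqrt\ld\rho)}{\jb\rho}\,e^{-\rho}\les\jb\rho^{-\frac12}e^{-\rho}.
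\end{equation}

Now set
\[
I(\vt)=\sqrt\ld\,\rho\int_{\pi/4}^\vt e^{i\ld\rho^2\Phi}\,d\vt'.
\]
By \eqref{phase}, we have $|\partial_\vt^2\Phi|\ge1$ outside $[\frac\pi8,\frac{3\pi}8]$. On that interval, $|\partial_\vt\Phi|\ge1$ and $|\partial^2_\vt\Phi|\les1$. Van der Corput's lemma and an integration by parts, respectively, give $|I|\les1$.

We integrate $I'm$ by parts in $\vt$. Since $m$ vanishes at $\vt=\frac\pi2$, the boundary terms are also controlled by the variation of $m$. Thus \eqref{var} yields \eqref{unif}.

\smallskip\noindent
$\bullet$ {\bf Step 4:} The limit.
Let $\rho$ lie in a fixed compact subset of $(0,\infty)$. Fix $M\ge1$, put $\vt_M=M\vt_1$, and let $d\to\infty$. Note that $\dl=o(\vt_1)$.

On $[\vt_M,\frac\pi8]$ and on $[\frac{3\pi}8,\frac\pi2-\vt_M]$, the derivative $\partial_\vt\Phi$ is monotone and has size $\ges\vt_M$. The first derivative test then gives $|I|\les M^{-1}$ on $[\vt_M,\frac\pi2-\vt_M]$ for large $d$. By \eqref{var}, this range contributes $O(M^{-1})$ to \eqref{T}. Thanks to the factor $\cos\vt$, the range $\vt\ge\frac\pi2-\vt_M$ contributes $O(\sqrt\ld\,\vt_M^2)=o(1)$.

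On $[0,\vt_M]$, we substitute $\vt=s\vt_1$. Since $\gamma^2=1+G_{13}\sin2\vp+O(\dl\vt)$, we have
\[
\ld\rho^2\Phi=-2s^2-\rho^2\ld G_{13}\sin2\vp+O\big(\ld(\vt^4+\dl\vt+\dl^2)\big),
\]
and the error is $o(1)$. Also, $\s=(\cos\vp,0,\sin\vp)+o(1)$, and the $\al_j$ are equicontinuous. The first factor of $m$ is
\[
1+O\big(|\be|(1+|\log s|+|\log\sin2\vp|)\big),
\]
which tends to $1$ in $L^1(ds\,d\vp)$. Hence this range contributes
\[
\cj{\al_2(0)}\int_0^Me^{-2is^2}ds\int_0^{\frac\pi2}\E\big[e^{-i\rho^2\ld G_{13}\sin2\vp}\big]\,\al_1(\rho\cos\vp)\,\al_3(\rho\sin\vp)\,d\vp+o(1).
\]
The variable $\ld G_{13}=\sqrt d\;\Theta_1\cdot\Theta_3$ converges in law to a standard real Gaussian. So the expectation converges to $\exp(-\frac12\rho^4\sin^22\vp)$, uniformly in $\rho$ and $\vp$. This is the kernel of $B$. Letting $M\to\infty$, we obtain \eqref{Tinf}.
\end{proof}

\section{Proof of Theorem \ref{THM:3}}\label{SEC:5}

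Let $K$ be a small closed disc centered at $c_*$, containing neither $0$ nor any other zero of $Z$. Fix a continuous branch of the argument on $K$. For $c\in K$, define $A>0$ and $\be=\be(c)$ by
\[
A^2=\sqrt{\frac{2}{\pi\ld}}\,|c|,\qquad\be=-\frac{\frac{3\pi}4+\arg c}{\log\ld}.
\]
Then $c=-2i\kappa A^2\ld^{\frac12-i\be}$, and $|\be|\log\ld$ is bounded. Equation \eqref{profile} becomes
\[
\al'+c\kappa^{-1}\TT_{d,\be(c)}(\al,\al,\al)=0.
\]

We first solve the relaxed problem
\begin{equation}\label{relaxed}
\al'+c\kappa^{-1}\TT_{d,\be(c)}(\al,\al,\al)=\mu\chi,\qquad\al=\al_*+h,\qquad(h,\mu)\in X_0\times\C .
\end{equation}
We allow $d=\infty$, where the operator is $\TT_\infty$. Since $\al(0)=1$, \eqref{relaxed} is equivalent to
\[
\mathcal L(h,\mu)=-c_*B(h,h)-(c-c_*)B(\al,\al)-c\kappa^{-1}\big(\TT_{d,\be(c)}-\TT_\infty\big)(\al,\al,\al).
\]
We choose a small ball in $X_0\times\C$, then shrink $K$, and then take $d$ large. By Lemma \ref{LEM:inv} and Proposition \ref{PROP:T}, $\mathcal L^{-1}$ applied to the right-hand side is a contraction of this ball, uniformly in $c\in K$ and $d$. Its fixed point $(h_d(c),\mu_d(c))$ is continuous in $c$, and $\mu_d\to\mu_\infty$ uniformly on $K$.

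For $d=\infty$, the right-hand side is a complex polynomial in $(h,c)$, so $\mu_\infty$ is holomorphic. We have $\mu_\infty(c_*)=0$. By Proposition \ref{PROP:limit} and the choice of $K$, $\mu_\infty$ has no other zero in $K$. Hence $\mu_\infty|_{\partial K}$ has a positive winding number about $0$. The same is true of $\mu_d|_{\partial K}$ for all $d\ge d_0$, if $d_0$ is large. The continuous function $\mu_d$ therefore vanishes at some $c\in K$.

We have found a solution $\al\in X$ of \eqref{profile} with $\al(0)=1$. Lemma \ref{LEM:ansatz} gives the solution $U$. Its profile $Q$ is radial, and it is smooth because $a$ decays exponentially.

It remains to show that $Q\notin L^d$. By \eqref{ansatz} and dominated convergence, $\ft U(t)$ converges in $\mathcal S'$, as $t\uparrow1$, to a non-zero multiple of $|\xi|^{1-d-2i\be}$. On the other hand, \eqref{U} is an $L^d$-isometric concentration of $Q$. If $Q$ were in $L^d$, then $U(t)$ would converge weakly to $0$. This completes the proof of Theorem \ref{THM:3}.

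\section{Perturbations of the self-similar solution}\label{SEC:6}

From now on, $d\ge d_0$ is fixed, $\|\cdot\|$ is the norm of $\A$, and $B(Q,\dl)$ is a closed ball in $\A$. For $u_0$ near $Q$, let $u$ be the corresponding solution, and set
\[
\RR(u_0)(y)=4^{-\frac12+i\be}\,u\big(\tfrac34,\tfrac y2\big).
\]
By Lemma \ref{LEM:LWP} and \eqref{U}, $\RR$ is smooth near $Q$ and $\RR(Q)=Q$. To study its derivative, we need the following compactness property.

\begin{lemma}\label{LEM:compact}
Let $I=[0,\frac34]$ and $V_1,V_2\in L^1(I;\A)$. Then the operator
\[
\mathcal Kh(t)=\int_0^tS(t-t')\big[V_1(t')S(t')h+V_2(t')\cj{S(t')h}\,\big]\,dt'
\]
is compact from $\A$ to $C(I;\A)$.
\end{lemma}

\begin{proof}
The norm of $\mathcal K$ is at most $\sum_j\|V_j\|_{L^1(I;\A)}$. So we may assume that the spatial Fourier transforms $\ft V_j(t,\zeta)$ are smooth and supported in $|\zeta|\le R$.

Let $\eta$ denote the frequency of $h$. The time integrals in the two terms have the phases $t'(2\eta\cdot\zeta+|\zeta|^2)$ and $t'(|\zeta-\eta|^2+|\eta|^2)$, respectively. Integrating by parts in $t'$, we obtain
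\[
\|\mathcal Kh\|_{C(I;\A)}\les\int|\ft h(\eta)|\int_{|\zeta|\le R}\Big(\frac1{\jb{2\eta\cdot\zeta+|\zeta|^2}}+\frac1{\jb\eta^2}\Big)d\zeta\,d\eta .
\]
The inner integral is $O(|\eta|^{-1}\log|\eta|)$ as $|\eta|\to\infty$. Hence $\mathcal K\mathbf 1_{|D|\le N}\to\mathcal K$ in norm as $N\to\infty$.

For fixed $N$ and $\|h\|\le1$, the Fourier transforms of $\mathcal K\mathbf 1_{|D|\le N}h$ have a common compact support and are bounded in $C^1_{t,\xi}$. By the Arzel\`a--Ascoli theorem, $\mathcal K\mathbf 1_{|D|\le N}$ is compact.
\end{proof}

\begin{proposition}\label{PROP:F}
There exist a real subspace $\EE\subset\A$ of finite dimension $k$, a bounded projection $\Pi$ onto $\EE$, a number $\theta<1$, and a map $F$ from a neighborhood of $Q$ to $\EE$ with the following properties.
\begin{itemize}
\item[\textup{(i)}] $F(Q+h)=\Pi h-\Psi(h)$, where $\Psi(0)=0$ and
\begin{equation}\label{quad}
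\|\Psi(h)-\Psi(h')\|\les(\|h\|+\|h'\|)\|h-h'\| .
\end{equation}
\item[\textup{(ii)}] If $F(u_0)=0$, then $\|\RR^j(u_0)-Q\|\les\theta^j\|u_0-Q\|$ for all $j\ge0$. The solution with data $u_0$ exists on $[0,1)$, and
\begin{equation}\label{conv}
(1-t)^{\frac12-i\be}u\big(t,\sqrt{1-t}\;\cdot\,\big)\longrightarrow Q\quad\text{in }\A\quad\text{as }t\uparrow1 .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
The linearization of \eqref{NLS} at $U$ on $I$ is $v=S(t)h+\mathcal Vv$, where
\[
\mathcal Vv(t)=-i\int_0^tS(t-t')\big[2|U|^2v+U^2\cj v\,\big](t')\,dt'.
\]
Since $\mathcal V$ is a Volterra operator, $1-\mathcal V$ is invertible on $C(I;\A)$. By Lemma \ref{LEM:compact}, the map $h\mapsto v-S(t)h=(1-\mathcal V)^{-1}\mathcal VS(t)h$ is compact. Therefore $L=D\RR(Q)$ is a compact perturbation of $h\mapsto4^{-\frac12+i\be}(S(\frac34)h)(\cdot/2)$, which has norm $\frac12$.

The spectrum of the complexification of $L$ in $\{|z|>\frac12\}$ thus consists of isolated eigenvalues of finite algebraic multiplicity. Choose $\theta\in(\frac12,1)$ such that none of them has modulus $\theta$. The Riesz projection $\Pi$ for $\{|z|>\theta\}$ is real and has finite rank. Let $\EE$ be its range and let $\Pi'=1-\Pi$. For some $\theta_-<\theta<\theta_+$ and all $j\ge0$,
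\begin{equation}\label{dich}
\|L^j\Pi'\|\les\theta_-^j,\qquad\|(L|_\EE)^{-j}\|\les\theta_+^{-j}.
\end{equation}

We now apply the Lyapunov--Perron method. The remainder $N(h)=\RR(Q+h)-Q-Lh$ satisfies an estimate of the form \eqref{quad}. Given small $h$, consider the system
\[
h_j=L^j\Pi'h+\sum_{0\le i<j}L^{j-1-i}\Pi'N(h_i)-\sum_{i\ge j}(L|_\EE)^{j-1-i}\Pi N(h_i),\qquad j\ge0 .
\]
By \eqref{dich}, the right-hand side is a contraction on a small ball for the norm $\sup_j\theta^{-j}\|h_j\|$. The fixed point has norm $O(\|h\|)$ and is Lipschitz in $h$. It satisfies $h_{j+1}=Lh_j+N(h_j)$ and $\Pi'h_0=\Pi'h$.

Set $\Psi(h)=\Pi h_0$. The formula for $h_0$ gives \eqref{quad}. If $F(Q+h)=0$, then $h_0=h$, and so $\RR^j(Q+h)=Q+h_j$. This proves (i) and the first claim in (ii).

Let $u_j$ be the solution on $I$ with data $\RR^j(u_0)$. By the scaling and phase symmetries, these solutions piece together to give $u$ on $[0,1)$. More precisely, if $1-t=4^{-j}(1-t')$ with $t'\in I$, then
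\[
(1-t)^{\frac12-i\be}u\big(t,\sqrt{1-t}\,y\big)=(1-t')^{\frac12-i\be}u_j\big(t',\sqrt{1-t'}\,y\big).
\]
Since $u_j\to U$ in $C(I;\A)$, we obtain \eqref{conv}.
\end{proof}

Since $\D$ is dense and $\EE$ is finite dimensional, $\Pi\D=\EE$. We fix a real-linear map $\iota_0:\EE\to\D$ with $\Pi\iota_0=\mathrm{Id}$.

\begin{lemma}\label{LEM:p}
The following holds for all sufficiently small $\dl>0$. Let $\iota:\EE\to\A$ be real-linear, with $\Pi\iota=\mathrm{Id}$ and $\|\iota\|\le2\|\iota_0\|$. Then, for any $N\ge1$ and $f_1,\dots,f_N\in B(Q,\dl)$, there is a unique $p\in\EE$ such that $\|p\|\le(\|\Pi\|+1)\dl$ and
\[
\sum_{i=1}^NF(f_i+\iota p)=0 .
\]
Moreover, $p$ depends continuously on $f_1,\dots,f_N$.
\end{lemma}

\begin{proof}
The equation reads
\[
p=\frac1N\sum_{i=1}^N\big[\Psi(f_i-Q+\iota p)-\Pi(f_i-Q)\big].
\]
By \eqref{quad}, the terms containing $\Psi$ have size $O(\dl^2)$ and Lipschitz constant $O(\dl)$ in $p$. So the right-hand side is a uniform contraction of the stated ball.
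\end{proof}

\section{Proofs of Theorems \ref{THM:1} and \ref{THM:2}}\label{SEC:7}

For $T>0$, we write $f_T(x)=T^{-1/2}f(x/\sqrt T)$. If $u$ is the solution with data $f$, then $T^{-1/2}u(t/T,x/\sqrt T)$ is the solution with data $f_T$. We fix $\dl$ as in Lemma \ref{LEM:p}.

We first recall the Borsuk--Ulam theorem that we need \cite{FH,Ra,Gu}, together with its short proof. For $\eps\in\{\pm1\}^N$ and $S\subset\{1,\dots,N\}$, let $\eps_S=\prod_{j\in S}\eps_j$.

\begin{lemma}\label{LEM:BU}
Let $\Sigma_j$ be a sphere of dimension $m_j=k2^{j-1}$, for $1\le j\le N$. For each non-empty $S\subset\{1,\dots,N\}$, let $F_S:\prod_j\Sigma_j\to\R^k$ be a continuous map such that
\[
F_S(\eps_1h_1,\dots,\eps_Nh_N)=\eps_SF_S(h_1,\dots,h_N)\qquad\text{for all }\eps\in\{\pm1\}^N .
\]
Then the maps $F_S$ have a common zero.
\end{lemma}

\begin{proof}
Let $\ell_j$ be the tautological line bundle of the $j$th factor of $\prod_j\R P^{m_j}$. Together, the $F_S$ define a section of $\bigoplus_{S\ne\emptyset}(\bigotimes_{j\in S}\ell_j)^{\oplus k}$. The top Stiefel--Whitney class of this bundle is
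\[
\prod_{S\ne\emptyset}\Big(\sum_{j\in S}x_j\Big)^k\ \in\ \mathbb F_2[x_1,\dots,x_N]/(x_1^{m_1+1},\dots,x_N^{m_N+1}).
\]
There are $2^{j-1}$ sets $S$ with largest element $j$. So, in the lexicographic order with $x_N>\dots>x_1$, the leading monomial of this product is $\prod_jx_j^{m_j}$. The class is therefore non-zero, and every section vanishes somewhere.
\end{proof}

It is essential below that $m_j$ does not depend on $N$.

\begin{proof}[Proof of Theorem \ref{THM:1}]
Choose $q\in\D$ with $\|q-Q\|\le\dl/2$. Let $T$ be so large that $f_T$ has Fourier support in $B(0,r_0)$ for every $f\in q+\iota_0\EE$. Let $n_1,n_2,\dots$ enumerate the indices $n\ne0$ with $b_n>0$. We treat the case of infinitely many indices; otherwise, Step 3 is simply omitted.

\smallskip\noindent
$\bullet$ {\bf Step 1:} The spheres.
Let $W_j\subset\D$ be a real subspace of dimension $k2^{j-1}+1$ such that, for $h\in W_j$, the function $h_T$ has Fourier support in $B(n_j,r_j)$, where $r_j<r_0$. Define
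\[
\Sigma_j=\{h\in W_j:\|h_T\|_{L^2}=b_{n_j}\}.
\]
By the Cauchy--Schwarz inequality, $\|h\|\les T^{1/2}r_j^{d/2}b_{n_j}$ on $\Sigma_j$. We take $r_j$ so small that
\begin{equation}\label{small}
\|h\|\le2^{-j-1}\dl\qquad\text{for all }h\in\Sigma_j .
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 2:} Finitely many signs.
Fix $N$ and let $\mathbf h=(h_1,\dots,h_N)\in\prod_{j\le N}\Sigma_j$. By \eqref{small}, the $2^N$ functions $q+\sum_{j\le N}\eps_jh_j$ lie in $B(Q,\dl)$. Let $p(\mathbf h)$ be given by Lemma \ref{LEM:p} for these functions, with $\iota=\iota_0$. It is continuous in $\mathbf h$. By uniqueness, it does not change when some $h_j$ is replaced by $-h_j$.

Consider the Walsh coefficients
\[
F_S(\mathbf h)=2^{-N}\sum_{\eps\in\{\pm1\}^N}\eps_S\,F\Big(q+\iota_0p(\mathbf h)+\sum_{j\le N}\eps_jh_j\Big)\in\EE\cong\R^k .
\]
By the choice of $p$, we have $F_\emptyset\equiv0$. The other coefficients satisfy the hypothesis of Lemma \ref{LEM:BU}, so they have a common zero $\mathbf h^N$. With $p^N=p(\mathbf h^N)$, we conclude that
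\begin{equation}\label{finite}
F\Big(q+\iota_0p^N+\sum_{j\le N}\eps_jh_j^N\Big)=0\qquad\text{for all }\eps\in\{\pm1\}^N .
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 3:} Infinitely many signs.
The spheres $\Sigma_j$ are compact and $p^N$ is bounded in $\EE$. Along a diagonal subsequence, we have $p^N\to p$ and $h_j^N\to h_j\in\Sigma_j$ for every $j$. By \eqref{small} and the continuity of $F$, we may pass to the limit in \eqref{finite}:
\begin{equation}\label{infinite}
F\Big(q+\iota_0p+\sum_{j\ge1}\eps_jh_j\Big)=0\qquad\text{for all }\eps\in\{\pm1\}^{\mathbb N}.
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 4:} Conclusion.
Define
\[
\phi=\Big(q+\iota_0p+\sum_{j\ge1}h_j\Big)_T .
\]
The series converges in $\A$ by \eqref{small} and in $L^2$ by orthogonality. By \eqref{plateau}, we have $\psi(D)\phi=(q+\iota_0p)_T$ and $\psi(D-n_j)\phi=(h_j)_T$, and all other blocks vanish. So $\phi$ has the prescribed block norms, and
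\[
\phi^\omega=g_0\Big(q+\iota_0p+\sum_{j\ge1}g_0g_{n_j}h_j\Big)_T .
\]

We apply \eqref{infinite} with $\eps_j=g_0g_{n_j}$. Proposition \ref{PROP:F}\,(ii), Lemma \ref{LEM:LWP}, and the symmetry $u\mapsto-u$ give $u\in C([0,T);L^2\cap\A)$ and the convergence to $g_0Q$ stated in (i). This convergence is uniform in space, and the rescaling preserves the $L^d$-norm. By Fatou's lemma,
\[
\liminf_{t\uparrow T}\|u(t)\|_{L^d}\ge\|Q\|_{L^d}=\infty .
\]
This proves (i).

By Lemma \ref{LEM:uniq}, a solution in $C([0,T];L^2\cap L^d)$ would coincide with $u$ on $[0,T)$, contradicting (i). Finally, both $S(t)\phi^\omega\in C(\R;L^2\cap\A)$ and $C([0,T];H^{\scrit})$ lie in this class. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}]
(i) Let $z\ne0$ be an atom. Lemma \ref{LEM:p} with $N=1$ and $f_1\in\D$ gives $u_0\in\D$ with $F(u_0)=0$. Let $\phi=u_0/z$. Only finitely many blocks $\psi(D-n)\phi$ are non-zero. With positive probability, all the corresponding $g_n$ equal $z$. Then $\phi^\omega=u_0$, and \eqref{conv} applies.

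\smallskip\noindent
(ii) Fix $\dl_1\le\frac12\|Q\|_{L^\infty}$ such that $\RR$ is Lipschitz on $B(Q,\dl_1)$, with a constant $M\ge2$. By Proposition \ref{PROP:F}\,(ii), we can decrease $\dl$ so that the zeros of $F$ produced by Lemma \ref{LEM:p} have their $\RR$-orbits in $B(Q,\dl_1/2)$.

Choose $q\in\D\cap B(Q,\dl/2)$ such that $\ft q$ does not vanish on a ball containing the Fourier supports of $\iota_0\EE$. This can be done by approximating the modulus and the argument of $\ft Q$ separately. Then $\iota_0e=m_e(D)q$ for $e\in\EE$, with $m_e\in C_c^\infty$ linear in $e$. As $\tau\to0$,
\[
m_e^\tau(\xi):=\sum_nm_e(\tau n)\psi(\xi/\tau-n)\longrightarrow m_e(\xi)
\]
uniformly. Hence the maps $\iota_\tau:e\mapsto m_e^\tau(D)q$ converge to $\iota_0$. Fix $\tau\le1$ so small that $\iota=\iota_\tau(\Pi\iota_\tau)^{-1}$ satisfies the hypotheses of Lemma \ref{LEM:p}.

Let $\mathcal N$ be the finite set of $n$ with $\psi(D/\tau-n)q\ne0$, and define
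\[
W\mathbf z=\sum_{n\in\mathcal N}z_n\psi(D/\tau-n)q,\qquad\mathbf z\in\C^{\mathcal N}.
\]
Then $W\mathbf 1=q$, where $\mathbf 1=(1,\dots,1)$, and $\iota=W\jmath$ for a real-linear injection $\jmath:\EE\to\C^{\mathcal N}$. Setting $T=\tau^2$ and $\phi=q_T$, we have $\phi^\omega=(W\mathbf g)_T$, where $\mathbf g=(g_n)_{n\in\mathcal N}$.

Let $\mathbf z$ range over a small ball about $\mathbf 1$ in the real affine space $\mathbf 1+(\jmath\EE)^\perp$. Lemma \ref{LEM:p} gives a continuous function $p(\mathbf z)$ with $F(W\mathbf z+\iota p(\mathbf z))=0$. For $0<\eta\le1$, the points
\[
\mathbf z+\jmath\big(p(\mathbf z)+e\big),\qquad e\in\EE,\quad\|e\|\le\eta,
\]
lie in a fixed bounded set and, by Fubini's theorem, fill a set of Lebesgue measure $\ges\eta^k$. Thus, with probability $\ges\eta^k$, the function $W\mathbf g$ is within $O(\eta)$ of one of these zeros of $F$.

Take $\eta=cM^{-j}$ with $c$ small. On this event, the first $j$ iterates of $W\mathbf g$ under $\RR$ remain in $B(Q,\dl_1)$. So $u^\omega$ exists up to the time $t_j=T(1-4^{-j})<1$, and
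\[
\|u^\omega(t_j)\|_{L^\infty}\ge2^{j-1}\|Q\|_{L^\infty}.
\]
This happens with probability $\ges M^{-kj}$ for every $j\ge1$, which proves (ii).
\end{proof}

\end{document}
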